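# Pinned distances and distinct-distance subsets in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $d\ge10$, every set of $n$ points in $\mathbb R^d$ contains a point from which there are $n^{2/d-o(1)}$ distinct distances. The exponent is optimal, so this settles the pinned Erdős distance problem in these dimensions up to the $o(1)$. The result follows from a sharp bound on isosceles triples. That bound also yields a subset of $n^{2/(3d)-o(1)}$ points with all distances distinct, asymptotically doubling the exponent of Conlon, Fox, Gasarch, Harris, Ulrich and Zbarsky.

## 1. Introduction

Erdős [7] asked how few distances $n$ points in $\mathbb R^d$ can determine. The grid determines $O(n^{2/d})$. We study two stronger forms of his question.

- The *pinned problem* asks for many distinct distances from a single point of the set.
- The *subset problem* asks for the largest $h_d(n)$ such that every $n$-point set contains $h_d(n)$ points with all distances distinct.

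### Previous results

For the unpinned problem, the exponent $2/d$ was proved by Guth and Katz [10] for $d=2$ and by Tidor, Yu and Zakharov [22] for $d=3$. A preprint of OpenAI [18] announces the higher-dimensional conjecture, and another [19] gives $n^{1-o(1)}$ pinned distances in the plane. I know these two preprints only at second hand, and neither is used here.

For pinned distances in higher dimensions, the best bounds I know come from the recursion of Solymosi and Vu [21], which improved on [1]. It gives the exponent $\frac2d-\frac{2}{d(d+2)}$. With optimal planar input it gives $\frac{2d+2}{d^2+2d-2}$ for even $d$ and $\frac{2d+2}{d^2+2d-5/3}$ for odd $d$. These are less than $2/d$ for all $d\ge3$.

For subsets in the plane, $n^{1/3}\ll h_2(n)\ll n^{1/2-c}$ by [3, 4, 13]. For $d\ge3$, Conlon, Fox, Gasarch, Harris, Ulrich and Zbarsky [5] proved, up to logarithmic factors,
$$n^{1/(3d-3)}\ll h_d(n)\ll n^{1/d}.$$
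I know of no later improvement to these exponents.

### New results

For a finite nonempty $Q\subset\mathbb R^d$, let
$$\iota(Q)=|Q|^{-3}\,\#\{(x,x',y)\in Q^3:\ |x-y|=|x'-y|\}.$$
Put
$$\beta_d=\min\Big\{\frac2d,\ \frac{11}{5(d+1)}\Big\},\qquad\text{so that }\beta_d=\frac2d\text{ for }d\ge10 .$$

**Theorem 1.** *Let $d\ge4$ and $\varepsilon>0$. Every set of $n$ points in $\mathbb R^d$ has a nonempty subset $Q$ with $\iota(Q)\le C_{d,\varepsilon}\,n^{-\beta_d+\varepsilon}$.*

**Corollary 2 (pinned distances).** *Let $d\ge4$ and $\varepsilon>0$. In any set $P$ of $n$ points in $\mathbb R^d$, all but $o(n)$ of the points determine at least $n^{\beta_d-\varepsilon}$ distinct distances to $P$.*

**Corollary 3 (subsets).** *For $d\ge4$ we have $h_d(n)\ge n^{\beta_d/3-o(1)}$. In particular, $h_d(n)\ge n^{2/(3d)-o(1)}$ for $d\ge10$.*

For $d\ge10$, the grid shows that the exponents in Theorem 1 and Corollary 2 are optimal. Corollary 2 improves the bounds above for every $d\ge5$, and Corollary 3 does so for every $d\ge4$. We do not reach the pinned exponent $2/d$ for $3\le d\le9$, and the true exponent of $h_d(n)$ remains open.

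The main ingredient concerns perpendicular bisectors. Throughout, lines count as circles. Write $B(x,x')$ for the bisector hyperplane of distinct points $x,x'$. A *circle partition* of a finite set $X$ is a partition into classes, each contained in a circle. Given one, let $w(B)$ be the number of ordered pairs of points from different classes whose bisector is $B$. Let $T(X)$ be the minimum of $\sum_B w(B)^2$ over all circle partitions of $X$.

**Theorem 4 (bisector energy).** *Let $\gamma=\max\{3-2/d,\ 14/5\}$. Every finite $X\subset\mathbb R^d$ satisfies $T(X)\le C_{d,\varepsilon}|X|^{\gamma+\varepsilon}$.*

This too is sharp for $d\ge10$, because the $n$-point grid has only $O(n^{1+2/d})$ bisectors.

Finally, we consider the subset problem for the grid itself, posed by Erdős and Guy [8]. For $d\ge3$, the known bounds for $\{1,\dots,N\}^d$ were $\Omega(N^{2/3}\log^{1/3}N)$, due to Lefmann and Thiele [14], and $O(N)$.

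**Proposition 5.** *For $d\ge3$, the grid $\{1,\dots,N\}^d$ contains $\Omega_d(N^{d/(d+1)})$ points with all distances distinct.*

### Outline and sources

If $\iota(P)\approx1/K$, a typical bisector contains about $n/K$ points. Section 4 shows that, apart from degeneracies, at most about $K^{d+1}/n$ hyperplanes are this rich. For $d\ge10$, Theorem 4 supplies about $n^{1+2/d}$ bisectors, which forces $K\gtrsim n^{2/d}$. Section 5 makes this precise and handles the degeneracies.

Bisector energy, and its interpretation as incidences between pairs of points, are due to Lund, Sheffer and de Zeeuw [16]. It was applied to planar pinned distances in [11], and pairs on rich circles were discarded in [15]. Applying Cauchy–Schwarz twice within one polynomial partition is an idea of Jing and Wu [12] for additive energy. Here the first application is to homotheties, and the second uses the fact that a bisector separates its two points. Section 4 refines the bound of Elekes and Tóth [6] on nondegenerate hyperplanes.

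## 2. Tools

Implied constants may depend on dimensions, on $\varepsilon$, and on degree bounds for varieties. Dependence on a partition parameter $r$ is shown by a subscript. In inductive proofs, $C$ is the constant being established, and implied constants do not depend on it.

We use four standard results.

**(T1) Polynomial partitioning** [9, §4]. Let $V\subset\mathbb C^d$ be an irreducible variety of dimension $e\ge1$ and bounded degree. Let $X\subset V(\mathbb R)$ be finite and let $r\ge2$. There is a real polynomial $f$ of degree $O(r^{1/e})$, not identically zero on $V$, such that each connected component of $V(\mathbb R)\setminus\{f=0\}$ contains at most $|X|/r$ points of $X$.

We call these components *cells*. By Bézout's theorem, $V\cap\{f=0\}$ is a union of $O_r(1)$ irreducible varieties of smaller dimension and degree $O_r(1)$.

**(T2) Counting components** [2]. Let $W$ be a real algebraic set of real dimension at most $e$, defined by polynomials of bounded degree. If $\deg f\le D$ with $D\ge1$, then $W\setminus\{f=0\}$ has $O(D^e)$ connected components. In particular, (T1) produces $O(r)$ cells.

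**(T3) Simplicial partitions** [17]. Let $k\ge1$, $r\ge2$ and $N\ge2r$. Any $N$ points in $\mathbb R^{k+1}$ can be split into at most $r$ parts, of sizes between $2$ and $4N/r$, each contained in a relatively open simplex, so that every hyperplane crosses $O(r^{k/(k+1)})$ of the simplices. Here *crosses* means meets but does not contain.

**(T4) Rich circles.** For $v$ larger than an absolute constant, $O(s^3/v^5+s/v)$ circles contain at least $v$ of $s$ given points in $\mathbb R^d$. This is the Pach–Sharir bound [20], applied after a generic projection to the plane.

We also use the fact that a generic linear map to $\mathbb R^k$ preserves the affine independence of all subsets of at most $k+1$ points of a given finite set.

## 3. Bisector energy

Lift $x\in\mathbb R^d$ to $\hat x=(x,|x|^2)$ on the paraboloid $\Pi\subset\mathbb R^{d+1}$. No three points of $\Pi$ are collinear. A set lies on a circle exactly when its lift lies in a 2-flat.

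The equation of $B(x,x')$ is $2(x-x')\cdot y=|x|^2-|x'|^2$. So for $x\ne x'$ and $z\ne z'$,
$$B(x,x')=B(z,z')\iff \hat z-\hat z'=\lambda(\hat x-\hat x')\ \text{ for some }\lambda\ne0 .$$
Call such a quadruple $(x,x',z,z')$ a *trapezoid*. Any three of its entries determine the fourth, by reflection.

A *homothety* is a map $g(p)=\lambda p+v$ of $\mathbb R^{d+1}$ with $\lambda\neq0$. Each trapezoid has a unique homothety with $g\hat x=\hat z$ and $g\hat x'=\hat z'$. We also write $g$ for the induced map on the first $d$ coordinates. Given a finite set $X$, put
$$R(g)=\{x\in X:\ g\hat x\in\hat X\}.$$

**Lemma 6.** *If $S\subset\Pi$ has at least two points, then at most two homotheties map $S$ into itself.*

*Proof.* Let $g\neq\mathrm{id}$ be such a homothety, and let $p\in S$ be a point it moves. The points $p,gp,g^2p$ are collinear and lie on $\Pi$. Hence $g^2p=p$, and $g$ has ratio $-1$. Two different maps of ratio $-1$ would compose to a nontrivial translation mapping $S$ into itself, which we have just excluded. ∎

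### 3.1 Trapezoids with a poor homothety

**Lemma 7.** *Let $X,Z\subset\mathbb R^d$ have at most $s$ points each, and let $\mathcal N$ be a set of $N$ pairs of points. Let $H$ be a bipartite graph between $X\times Z$ and $\mathcal N$ in which $(x,z)$ is joined to $(x',z')$ only if $(x,x',z,z')$ is a trapezoid. Suppose that any two vertices of $X\times Z$ have at most $u$ common neighbours, where $u\ge1$. Then $H$ has at most*
$$N+Cs^{4/3+\varepsilon}u^{1/3}N^{2/3}$$
*edges, where $C=C(d,\varepsilon)$.*

*Proof.* We prove this for $X\subset V$ and $Z\subset V'$, where $V,V'$ are irreducible of bounded degree and of dimensions $e,e'$. We use induction on $e+e'$ and then on $s$. If $e=0$ or $e'=0$, every vertex of $\mathcal N$ has degree at most one, and we are done.

Delete the vertices of $\mathcal N$ of degree at most one, losing at most $N$ edges. Let $N$ now count the remaining vertices. Then $N\le us^4$, so
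$$N\le\Phi:=s^{4/3}u^{1/3}N^{2/3}.$$
It suffices to bound the number of remaining edges by $Cs^\varepsilon\Phi$. This is clear for bounded $s$.

Apply (T1) to $X$ and to $Z$ with a large constant $r$, obtaining polynomials $f$ and $f'$. By induction on $e+e'$, there are $O_r(s^\varepsilon\Phi)$ edges with $f(x)f'(z)=0$.

For $(x',z')\in\mathcal N$, consider the real algebraic set of all $(x,z,\omega)\in V(\mathbb R)\times V'(\mathbb R)\times\mathbb R$ with
$$(\hat x-\hat x')\wedge(\hat z-\hat z')=0,\qquad \omega|x-x'|^2|z-z'|^2=1 .$$
Its projections to $x$ and to $z$ are both injective, so its dimension is at most $e_0=\min(e,e')$. The polynomial $f(x)f'(z)$ has degree $O(r^{1/e_0})$. By (T2), the vertex $(x',z')$ has neighbours in only $O(r)$ of the $O(r^2)$ products of two cells.

Let $N_{ij}$ vertices of $\mathcal N$ have a neighbour in the product of cells $i$ and $j$. Then $\sum N_{ij}=O(rN)$. By induction on $s$ and Hölder's inequality, these products account for at most
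$$\sum_{i,j}\Big(N_{ij}+C(s/r)^{4/3+\varepsilon}u^{1/3}N_{ij}^{2/3}\Big)=O(r\Phi)+O(Cr^{-\varepsilon}s^\varepsilon\Phi)$$
edges. Choosing $r$ large and then $C$ large closes the induction. ∎

**Lemma 8.** *Every set $X$ of $s$ points has a circle partition with the following property. For each $R_0$, there are $O_{R_0}(s^{14/5+\varepsilon})$ trapezoids in $X^4$ such that $x,x'$ lie in different classes and the homothety satisfies $|R(g)|\le R_0$.*

*Proof.* We may assume that $s$ is large. Call a circle *huge* if it contains more than $s^{4/5}$ points of $X$. By (T4) there are $O(s^{1/5})$ huge circles. Assign each point on a huge circle to one such circle, and make all other points singletons. This is the partition.

Only $O(s^{2/5})$ points lie on two huge circles. So $O(s^{7/5})$ pairs from different classes lie on a common huge circle. By (T4), the number of pairs on circles with between $s^{2/5}$ and $s^{4/5}$ points is at most
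$$\sum_{v}O\big(v^2(s^3/v^5+s/v)\big)=O(s^{9/5}),$$
where $v$ runs dyadically over that range. Each pair $(x,x')$ begins at most $s$ trapezoids. At a cost of $O(s^{14/5})$, we may therefore restrict to trapezoids in which every circle through $x$ and $x'$ has at most $s^{2/5}$ points.

Regard these trapezoids, with $|R(g)|\le R_0$, as the edges of a graph as in Lemma 7. Let $(x',z')$ be a common neighbour of distinct vertices $(x,z)$ and $(x_1,z_1)$, and let the two ratios be $\lambda$ and $\lambda_1$. We have $x\ne x_1$, since otherwise $z=z_1$. So $\hat x,\hat x_1,\hat x'$ are distinct, and hence not collinear. Subtracting the two trapezoid equations gives
$$\hat z-\hat z_1=\lambda(\hat x-\hat x_1)+(\lambda-\lambda_1)(\hat x_1-\hat x').$$
There are two cases.

- If $\hat z-\hat z_1$ is a multiple of $\hat x-\hat x_1$, then $\lambda=\lambda_1$ is that multiple. The two given vertices thus determine $g$, and $x'\in R(g)$ has at most $R_0$ possible values.
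- Otherwise $\hat x'$ lies in the 2-flat through $\hat x$ and $\hat x_1$ parallel to $\hat z-\hat z_1$. So $x'$ lies on a fixed circle through $x$, and has at most $s^{2/5}$ possible values.

In both cases $x'$ determines $z'$. Lemma 7 with $N=s^2$ and $u=R_0+s^{2/5}$ gives the result, since $8/3+2/15=14/5$. ∎

### 3.2 Proof of Theorem 4

Let $s=|X|$. We prove $T(X)\le Cs^{\gamma+\varepsilon}$ for $X\subset V(\mathbb R)$, where $V$ is irreducible of dimension $e\le d$ and bounded degree. We use induction on $e$ and then on $s$. The cases $e=0$ and $s=O(1)$ are trivial.

Apply (T1) with a large constant $r$. Partition $X$ into sets $X_1,\dots,X_a$, one for each cell, and $O_r(1)$ further sets $X_{a+1},X_{a+2},\dots$, each lying on an irreducible variety of smaller dimension. Choose an optimal circle partition of each $X_i$, with weight function $w_i$. Put
$$w'=\sum_{i\le a}w_i,\qquad w''=\sum_{i>a}w_i .$$
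By induction on $e$, we have $\|w''\|_2^2=O_r(s^{\gamma+\varepsilon})$.

**Step 1: a bisector occurs in few cells.** Suppose that $w_i(B)>0$ with $i\le a$. Then cell $i$ has points strictly on both sides of $B$. Being connected, it meets $B$. Also $V\not\subset B$, so $V(\mathbb R)\cap B$ has dimension at most $e-1$. By (T2), $B$ meets $O(r^{1-1/e})$ cells. Cauchy–Schwarz gives
$$\|w'\|_2^2\le O(r^{1-1/e})\sum_{i\le a}T(X_i).\tag{1}$$

**Step 2: a homothety uses few pairs of cells.** By Lemma 6, at most two homotheties map the lift of $V(\mathbb R)$ into itself. They account for at most $2s^2$ trapezoids, and we set them aside.

For any other $g$, the set $V_g=\{x\in V:g\hat x\in\hat V\}$ is a proper subvariety of $V$, defined in bounded degree. On each component of
$$V_g(\mathbb R)\setminus\{f(x)f(gx)=0\},$$
the cells containing $x$ and $gx$ are constant. Put $R_{ij}(g)=\{x\in R(g)\cap X_i:gx\in X_j\}$. By (T2), only $O(r^{1-1/e})$ of these sets with $i,j\le a$ are nonempty. Hence
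$$|R(g)|^2\le c\,r^{1-1/e}\sum_{i,j\le a}|R_{ij}(g)|^2+c_r\sum_{\max(i,j)>a}|R_{ij}(g)|^2.\tag{2}$$
Here $c$ is independent of $r$, and we may take $c_r\ge cr^{1-1/e}$.

**Step 3: pairs within one class.** Call $(x,x')\in R(g)^2$ *bad* if $x,x'$ lie in the same class, or if $gx,gx'$ do. This includes $x=x'$. Let $\psi(g)$ be the sum of $|R(g)\cap S|^2$ over the classes $S$ with $|R(g)\cap S|\ge3$. The number of bad pairs is at most
$$4|R(g)|+\psi(g)+\psi(g^{-1}).$$

We claim that $\sum_g\psi(g)\le2s^2$. Suppose that $|R(g)\cap S|\ge3$. Let $U$ be the 2-flat spanned by $\hat S$, and let $\varphi(x,t)=|x|^2-t$. If $g$ has ratio $\lambda$, then $\varphi\circ g-\lambda^2\varphi$ is an affine function. It vanishes at three non-collinear points of $U$, and hence on all of $U$. So $g$ maps $\Pi\cap U$ onto $\Pi\cap U'$, where $U'=gU$ is a translate of $U$.

By Lemma 6, at most two homotheties do this for a given $U'$. Each has $|R(g)\cap S|^2\le|S|\,|\hat X\cap U'|$. Summing over the disjoint flats $U'$ and then over $S$ proves the claim.

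**Step 4: the recurrence.** Summed over all $g$, the number of pairs in $R_{ij}(g)^2$ that are not bad is at most $\sum_Bw_i(B)w_j(B)$. Indeed, each such pair gives a trapezoid, and that trapezoid determines $g$.

When $|R(g)|>8c_r$, the contribution $4c_r|R(g)|$ of bad pairs can be absorbed into the left side of (2). Therefore
$$\begin{aligned}
\sum_{|R(g)|>8c_r}|R(g)|^2
&\le O(r^{1-1/e})\|w'\|_2^2+O_r\big(\|w'\|_2\|w''\|_2+\|w''\|_2^2+s^2\big)\\
&\le O(r^{1-1/e})\|w'\|_2^2+O_r(s^{\gamma+\varepsilon}),
\end{aligned}$$
where the second line uses the AM–GM inequality on the mixed term.

This bounds all trapezoids with $|R(g)|>8c_r$. For the others, use the partition of $X$ from Lemma 8, with $R_0=8c_r$. Together with (1) and induction on $s$, this gives
$$T(X)\le O(r^{2-2/e})\sum_{i\le a}T(X_i)+O_r(s^{\gamma+\varepsilon})
\le\Big(O(Cr^{3-2/e-\gamma-\varepsilon})+O_r(1)\Big)s^{\gamma+\varepsilon}.$$
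Since $3-2/e\le\gamma$, choosing $r$ large and then $C$ large completes the proof. ∎

## 4. Counting rich flats

Call a finite set $A$ *$k$-spread* if its affine hull $\operatorname{aff}A$ has dimension $k$ and every proper subflat contains at most half of $A$.

Every finite set $A$ of affine dimension at most $k$ splits into $O(\log 2|A|)$ spread *pieces*, at most one of which has dimension $k$. To see this, choose a flat $U\subset\operatorname{aff}A$ maximizing $2^{-\dim U}|A\cap U|$. The set $A\cap U$ is spread and has at least $2^{-k}|A|$ points. Remove it and repeat. A piece of dimension $k$ ends the process.

**Lemma 9.** *Let $Z$ be a set of $N$ points in a real affine space, and let $\mathcal A$ be a multiset of $t$ $k$-spread subsets of $Z$. Suppose that*

1. *each $k$-flat is the hull of at most $M$ members of $\mathcal A$, and*
2. *for distinct $b,b'\in Z$, at most $\Delta$ members $A$ satisfy $b\in A$ and $b'\in\operatorname{aff}A$.*

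*Then, for some $C=C(k,\varepsilon)$,*
$$I:=\sum_{A\in\mathcal A}|A|\le CN^\varepsilon(\Delta N+\Phi),\qquad\text{where }\ \Phi=M^{\frac1{k+2}}(tN)^{\frac{k+1}{k+2}}.$$

*Proof.* We use induction on $k$ and then on $N$. Since $t\le MN^{k+1}$, we have $t\le\Phi$. This settles the case $k=0$ and the case of bounded $N$. After a generic linear map, we may assume that $Z\subset\mathbb R^{k+1}$.

Put $\rho=I/(tN)$ and discard the members with fewer than $\rho N/2$ points. The remaining members have total size at least $I/2$. For $i<k$, we claim that
$$\text{each }i\text{-flat lies in the hulls of at most }M(4/\rho)^{k-i}\text{ remaining members.}\tag{3}$$
Indeed, each such member $A$ contains at least $(\rho N/4)^{k-i}$ ordered $(k-i)$-tuples which, together with the given flat, span $\operatorname{aff}A$. Each tuple in $Z^{k-i}$ arises from at most $M$ members.

Apply (T3) with a large constant $r$, obtaining parts $Z_j$. First consider the incidences $b\in A$ for which $\operatorname{aff}A$ contains the simplex of the part containing $b$. There are at most $\Delta N$ of them, by hypothesis 2 applied to $b$ and another point of its part.

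For all other pairs $(A,Z_j)$, split $A\cap Z_j$ into spread pieces. The pieces inherit hypothesis 2, because pieces of the same member are disjoint. Let $I_i$ be the total size of the $i$-dimensional pieces. Then
$$I/2\le\Delta N+I_0+\dots+I_k .$$

*Case 1: $I_0+\dots+I_{k-1}\le I/4$.* Let $t_j$ be the number of $k$-dimensional pieces in $Z_j$. These pieces satisfy hypothesis 1, and $\sum_jt_j=O(tr^{k/(k+1)})$ by (T3). Hölder's inequality gives
$$\sum_j(t_j|Z_j|)^{\frac{k+1}{k+2}}=O\big((tN)^{\frac{k+1}{k+2}}\big).$$
By induction on $N$,
$$I\le4\Delta N+4I_k\le\big(4+O(Cr^{-\varepsilon})\big)N^\varepsilon(\Delta N+\Phi).$$
This suffices when $r$ and $C$ are large.

*Case 2: $I_i\ge I/(4k)$ for some $i<k$.* There are $O_r(t\log N)$ pieces of dimension $i$. By (3), only $O_r(M\rho^{i-k}\log N)$ of them have any given hull. Apply the lemma for $i$, with $\varepsilon/2$, to all these pieces together. This gives
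$$I\le E\Big(\Delta N+(M\rho^{i-k})^{\frac1{i+2}}(tN)^{\frac{i+1}{i+2}}\Big),\qquad 1\le E=O_r(N^\varepsilon).$$
If the first term dominates, then $I\le2E\Delta N$. Otherwise, substituting $I=\rho tN$ gives
$$\rho^{k+2}\le(2E)^{i+2}M/(tN),$$
and so $I\le2E\Phi$. Either bound suffices when $C$ is large. ∎

**Proposition 10.** *For all $d$ and $\varepsilon>0$ there is a constant $C$ with the following property. Let $Y\subset\mathbb R^d$ have $t$ points, with at most $n_i$ on any $i$-flat. Let $Y_1,\dots,Y_N\subset Y$ have distinct hulls of dimension $e<d$, and at least $v$ points each. Suppose that every proper subflat of $\operatorname{aff}Y_j$ contains at most $|Y_j|/(Ct^\varepsilon)$ points of $Y_j$. Then*
$$N\le Ct^\varepsilon\Big(\frac tv+\sum_{k=1}^{e}\frac{n_{e-k}\,t^{k+1}}{v^{k+2}}\Big).$$

*Proof.* The case $e=0$ is trivial. Note that $N\le t^d$. By dyadic decomposition we may assume that $v\le|Y_j|<2v$ for all $j$.

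Project generically to $\mathbb R^{e+1}$ and translate, so that the hulls become distinct hyperplanes $\{y:y\cdot b_j=1\}$. For each $y\in Y$, split the set $\{b_j:y\in Y_j\}$ into $O(\log2t)$ spread pieces, of dimension at most $e$. The pieces have total size at least $Nv$. Those of dimension $0$ contribute $O(t\log 2t)$.

Fix $k\ge1$. If a $k$-flat $U$ is the hull of a piece belonging to $y$, then $y\cdot b=1$ for all $b\in U$. This confines $y$ to an $(e-k)$-flat. So hypothesis 1 of Lemma 9 holds with $M=O(n_{e-k}\log2t)$.

If a piece belonging to $y$ contains $b_j$ and has $b_l\neq b_j$ in its hull, then $y\in Y_j\cap\operatorname{aff}Y_l$. So hypothesis 2 holds with $\Delta=2v/(Ct^\varepsilon)$.

Lemma 9 now gives, for every $\eta>0$,
$$Nv\le O_\eta(t^\eta)\Big(\Delta N+t+\sum_{k=1}^e n_{e-k}^{\frac1{k+2}}(tN)^{\frac{k+1}{k+2}}\Big).$$
Take $\eta$ small and $C$ large. The term $\Delta N$ is then absorbed into the left side, and solving for $N$ gives the result. ∎

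## 5. Proof of Theorem 1

Call a finite set $P$ *$K$-isosceles* if $\iota(Q)\ge1/K$ for every nonempty $Q\subset P$. This property passes to subsets. We write $U\lessapprox U'$ for $U\le K^{o(1)}U'$ as $K\to\infty$, uniformly in $P$.

Every $P$ is $K$-isosceles for $K=1/\min_Q\iota(Q)$. So it suffices to show that a $K$-isosceles set $P\subset\mathbb R^d$ has
$$n:=|P|\lessapprox K^{1/\beta_d}.$$
Let $\mu$ be the uniform probability measure on $P$, and let $\mu_i$ be the largest measure of an $i$-flat. Then
$$\frac1K\le\iota(P)=\frac1n+\frac1{n^2}\sum_{x\ne x'}\mu\big(B(x,x')\big).\tag{4}$$

### 5.1 Preliminary bounds, valid for all $d\ge1$

**Lemma 11.** *Every $i$-flat and every $i$-dimensional sphere contains at most $2K^i$ points of $P$.*

*Proof.* This is clear for $i=0$. Let $S$ be such a flat or sphere, and let $Q=P\cap S$. Since $\iota(Q)\ge1/K$, some sphere centred at a point of $Q$, possibly of radius zero, contains at least $|Q|/K$ points of $Q$. It meets $S$ in an $(i-1)$-sphere or a point. Now use induction. ∎

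In particular, $n\le2K^d$. Let $\varepsilon$ tend to zero slowly with $K$ in Proposition 10. We obtain a parameter $\Lambda=K^{o(1)}$, with $\Lambda\ge2$, for which the following holds.

Call a nonempty finite set *thick* if every proper subflat of its hull contains at most a $1/\Lambda$ fraction of it. If $Y\subset P$ has $N$ thick subsets with distinct $e$-dimensional hulls, where $e<d$, and each has measure at least $\rho$, then
$$N\lessapprox q+\frac1\rho\sum_{k=1}^{e}\mu_{e-k}\,q^{k+1},\qquad q=\frac{\mu(Y)}\rho .\tag{5}$$

**Lemma 12.** *Every $i$-flat contains $\lessapprox K^{(i+1)/2}$ points of $P$.*

*Proof.* Subsets of $P$ are $K$-isosceles, so it suffices to treat $i=d$. We may assume that $n\ge4K$. Then the bisectors with $\mu(B)\ge1/(4K)$ contribute at least $1/(2K)$ to (4).

For each such $B$, choose a flat $F\subset B$ maximizing $\Lambda^{-\dim F}\mu(F)$. Then $F\cap P$ is thick with hull $F$, and $\mu(F)\ge\Lambda^{-d}\mu(B)\gtrapprox1/K$.

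Consider the distinct chosen flats of dimension $e$. By (5), Lemma 11 and dyadic summation,
$$\sum_F\mu(F)\lessapprox1+K^{e+1}/n\lessapprox K^{e+1}/n .$$
The last step holds because the existence of even one such flat gives $n/K\lessapprox K^e$.

Given $x$ and $F$, the points $x'$ with $B(x,x')\supset F$ lie on a sphere of dimension $d-e-1$. So there are at most $2K^{d-e-1}$ of them. Hence
$$\frac1K\lessapprox\sum_e\frac{K^{e+1}}n\cdot\frac{K^{d-e-1}}n\lessapprox\frac{K^d}{n^2},$$
as required. ∎

### 5.2 Setup

Now let $d\ge4$. Put $m=K^{1/2}$ and $\sigma=\max\{0,(10-d)/11\}$, so that $\sigma=0$ for $d\ge10$. One checks that
$$d+\sigma=2/\beta_d,\qquad(4-\gamma)(d+\sigma)=d+2-\sigma,\qquad d+5\sigma\ge6 .$$
Fix $\varepsilon>0$. Suppose, for a contradiction, that $K$ is large and $n\ge m^{d+\sigma+\varepsilon}$. By Lemma 12,
$$\mu_i\lessapprox m^{i+1-d-\sigma-\varepsilon},\qquad\mu_0\le m^{-d-\sigma}.\tag{6}$$

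Fix a circle partition of $P$ as in Theorem 4, and put $\nu(B)=w(B)/n^2$. Then
$$\nu(B)\le\frac1n,\qquad\sum_B\nu(B)^2\lessapprox n^{\gamma-4}\le m^{-(d+2-\sigma)-\varepsilon}.\tag{7}$$
By Lemma 11, at most $2Kn$ ordered pairs lie within a class, including the diagonal pairs. Since $K^2/n\to0$, inequality (4) gives
$$m^2\sum_B\nu(B)\mu(B)\ge1-o(1).\tag{8}$$
We will show that the left side is at most $1/2+o(1)$.

### 5.3 The cores of the bisectors

For each bisector $B$, start with $B\cap P$. As long as some $(d-2)$-flat in $B$ contains more than a $1/\Lambda$ fraction of the remaining points, delete the points on that flat. This stops after at most
$$L=\lceil\Lambda\log n\rceil+1=K^{o(1)}$$
steps. The remaining set $Y_B$, the *core* of $B$, is either empty or thick with hull $B$.

Put $G(B)=m^2\mu(Y_B)$ and $\mathcal B_G=\{B:G(B)\ge G\}$. For $1\lessapprox G\le m$, estimates (5) and (6) give
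$$|\mathcal B_G|\lessapprox\frac{m^2}G+\sum_{k=1}^{d-2}m^{2-\sigma}\Big(\frac mG\Big)^{k+2}+m^{1-\sigma}\Big(\frac mG\Big)^{d+1}\lessapprox m^{d+2-\sigma}G^{-d}.\tag{9}$$
By (7) and Cauchy–Schwarz, in the same range,
$$\nu(\mathcal B_G)\lessapprox m^{-\varepsilon/2}G^{-d/2}.\tag{10}$$

Sum dyadically over $1/4\le G\le m$, and use $G(B)\le m^2$ on $\mathcal B_m$. Since $d\ge4$, we get
$$\sum_B\nu(B)G(B)\le\tfrac14+o(1).$$
This bounds the contribution of the cores to (8). The deleted flats of measure less than $1/(4Lm^2)$ contribute at most another $1/4$.

Group the other $(d-2)$-flats into $O(\log K)$ dyadic families
$$\mathcal F=\{F:\ \tau\le m^2\mu(F)<2\tau\}.$$
By (6), we need only consider $1\lessapprox\tau\le m^{1-\sigma}$. Fix one family, and let $j(B)$ be the number of its members contained in $B$. To reach a contradiction, it suffices to prove
$$W:=\sum_B\nu(B)j(B)\lessapprox m^{-\varepsilon/4}/\tau .\tag{11}$$

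### 5.4 Bisectors containing many rich flats

By (6), $\mu_{d-3}\lessapprox m^{-2-\varepsilon}$. So for large $K$,
$$\Lambda L\,\mu_{d-3}\le\tau/(2m^2).\tag{12}$$
Thus, for $F\in\mathcal F$, every subset of $F\cap P$ of measure at least $\tau/(2m^2)$ is thick with hull $F$. By (5) and (6),
$$|\mathcal F|\lessapprox\frac{m^2}\tau+\sum_{k=1}^{d-3}m\Big(\frac m\tau\Big)^{k+2}+\Big(\frac m\tau\Big)^d\lessapprox\frac{m^d}{\tau^2}.\tag{13}$$

We claim that
$$\Sigma:=\sum_{B:\,j(B)>2L}\nu(B)j(B)\lessapprox m^{-\varepsilon/2}\tau^{-2}.\tag{14}$$

Suppose that $j(B)>2L$. At least half of the flats counted by $j(B)$ were not deleted when $Y_B$ was formed. Each of these flats $F$ meets every deleted flat in dimension at most $d-3$. So (12) gives $\mu(F\cap Y_B)\ge\tau/(2m^2)$. In particular, $q:=2G(B)/\tau\ge1$.

If $G(B)\le m$, then $q\lessapprox m$. Applying (5) with $Y=Y_B$ gives
$$j(B)\lessapprox q+\sum_{k=1}^{d-2}m^{1-k}q^{k+1}\lessapprox q^2.$$
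By (10), these bisectors contribute to $\Sigma$ at most
$$K^{o(1)}\max_{\tau/2\le G\le m}(G/\tau)^2\,m^{-\varepsilon/2}G^{-d/2}\lessapprox m^{-\varepsilon/2}\tau^{-2}.$$

The other bisectors belong to $\mathcal B_m$. Two hyperplanes share at most one $(d-2)$-flat, so
$$\sum_{B\in\mathcal B_m}j(B)\le|\mathcal F|+|\mathcal B_m|^2.$$
By (7), (9) and (13), these bisectors contribute to $\Sigma$ at most
$$K^{o(1)}\,\frac{m^d\tau^{-2}+m^{4-2\sigma}}n\lessapprox m^{-\varepsilon}\tau^{-2}.$$
Here we used $\tau\le m^{1-\sigma}$ and $d+5\sigma\ge6$. This proves (14).

### 5.5 Cutting the circles

The *axis* of a circle other than a line is the $(d-2)$-flat of points equidistant from all its points. Distinct circles with the same axis are disjoint. Moreover, $B(x,x')\supset F$ exactly when $x$ and $x'$ lie on a circle with axis $F$.

Let $\mathcal C$ be the set of circles that have their axis in $\mathcal F$ and contain at least two points of $P$. A pair $x\ne x'$ of points of $P$ lies on exactly $j(B(x,x'))$ of them. Hence
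$$n^2W\le\sum_{\Gamma\in\mathcal C}|\Gamma\cap P|^2,\qquad\sum_{\Gamma\in\mathcal C}|\Gamma\cap P|\le n|\mathcal F| .$$

Put $D=\tau m^{\varepsilon/4}$. Project generically to the plane, so that these circles become distinct ellipses, and apply (T1) there with $r=D^2$. Call an ordered pair of distinct points *near* if both lie in one cell. There are at most $n^2/D^2$ near pairs.

Only $O(D)$ of the ellipses lie in the zero set of the partitioning polynomial. By Lemma 11, they contribute $O(DK^2)$ to $\sum|\Gamma\cap P|^2$. Every other ellipse meets $O(D)$ cells and has $O(D)$ points on the zero set. For these, Cauchy–Schwarz gives
$$|\Gamma\cap P|^2\le O(D)\big(|\Gamma\cap P|+\#\{\text{near pairs on }\Gamma\}\big).$$

We count the near pairs, summed over $\Gamma$, in three groups.

- Pairs within one class contribute at most $n|\mathcal F|+2Kn$. This is because a class meets $\Gamma$ in at most two points, unless $\Gamma$ is the unique circle containing that class.
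- Pairs from different classes with $j(B)>2L$ contribute at most $n^2\Sigma$.
- The remaining near pairs contribute at most $2Ln^2/D^2$.

We also have $K/n\le m^{-2-\varepsilon}\le m^{-\varepsilon}\tau^{-2}$. With (13) and (14), this gives
$$W\le O(D)\Big(\frac L{D^2}+\Sigma+\frac{|\mathcal F|+K}n\Big)\lessapprox\frac1D+\frac{Dm^{-\varepsilon/2}}{\tau^2}=\frac{2m^{-\varepsilon/4}}\tau .$$
This is (11), which contradicts (8). Theorem 1 follows. ∎

## 6. The corollaries and the grid

**Proof of Corollary 2.** Let $P_0$ be the set of $y\in P$ for which $|x-y|$ takes at most $K$ values as $x$ ranges over $P$. By Cauchy–Schwarz, $P_0$ is $K$-isosceles. So Theorem 1 gives $|P_0|\le K^{1/\beta_d+o(1)}$. For $K=n^{\beta_d-\varepsilon}+1$, this is $o(n)$. ∎

**Proof of Corollary 3.** Take $Q$ from Theorem 1. Let $p_y(\delta)$ be the fraction of $Q$ at distance $\delta$ from $y$. For independent uniform points $x,y,x',y'$ of $Q$,
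$$\Pr\big(|x-y|=|x'-y'|\big)=\sum_\delta\big(\mathbb E_y\,p_y(\delta)\big)^2\le\mathbb E_y\sum_\delta p_y(\delta)^2=\iota(Q).$$
The events $|x-y|=|x'-y|$ and $x=x'$ also have probability at most $\iota(Q)$.

Sample $2t$ independent points of $Q$. The expected number of repeated points and of pairs of equal distances is $O(t^4\iota(Q))$. This is at most $t$ for $t=\lfloor c\,\iota(Q)^{-1/3}\rfloor$, with $c$ a small constant. Deleting one sampled point from each coincidence leaves at least $t$ points with all distances distinct. ∎

**Proof of Proposition 5.** Let $N$ be large, and choose a prime $p$ between $4N^{d/(d+1)}$ and $8N^{d/(d+1)}$. There are fewer than $p/4$ nonzero vectors $u\in\mathbb Z^d$ with $\|u\|_\infty\le N/p$, and none of them vanishes modulo $p$.

A random $v$ modulo $p$ has $v\cdot u\equiv0$ with probability $1/p$ for each such $u$. It has $|v|^2\equiv0$ with probability at most $2/p$. So we can fix $v\in\mathbb Z^d$ for which none of these congruences holds.

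There are $p^{d-1}$ lines with direction $v$ in $\mathbb F_p^d$. Hence some set $S$ of at least $N^d/p^{d-1}\gg p^2$ grid points reduces into a single such line. Put $\phi(x)=v\cdot x\bmod p^2$.

The map $\phi$ is injective on $S$. Indeed, $\phi(x)=\phi(y)$ first forces $x\equiv y\pmod p$, because $|v|^2\not\equiv0$. Then $x-y=pu$ with $v\cdot u\equiv0\pmod p$, so $u=0$.

For $x,y\in S$, every $2\times2$ minor of the pair $(v,x-y)$ is divisible by $p$. Lagrange's identity therefore gives
$$|v|^2|x-y|^2\equiv(\phi(x)-\phi(y))^2\pmod{p^2}.\tag{15}$$

Choose a prime $\ell$ with $p/8<\ell<p/2$. The Erdős–Turán set
$$\{i+p\,(i^2\bmod\ell):\ 0\le i<\ell\}$$
is a Sidon set in $\mathbb Z/p^2\mathbb Z$, and its elements are distinct modulo $p$. By averaging, some translate of it contains $\gg p$ elements of $\phi(S)$. Let $S'\subset S$ be the set of their preimages.

For distinct $x,y\in S'$, the difference $\phi(x)-\phi(y)$ is a unit modulo $p^2$. By (15), the distance $|x-y|$ determines this unit up to sign. The Sidon property then determines $\{x,y\}$. So all distances in $S'$ are distinct. ∎

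## References

1. B. Aronov, J. Pach, M. Sharir, G. Tardos, Distinct distances in three and higher dimensions, *Combin. Probab. Comput.* 13 (2004).
2. S. Barone, S. Basu, Refined bounds on the number of connected components of sign conditions on a variety, *Discrete Comput. Geom.* 47 (2012).
3. M. Charalambides, A note on distinct distance subsets, *J. Geom.* 104 (2013).
4. F. C. Clemen, J. Führer, O. Roche-Newton, Geometric Sidon problems, arXiv:2606.05841.
5. D. Conlon, J. Fox, W. Gasarch, D. G. Harris, D. Ulrich, S. Zbarsky, Distinct volume subsets, *SIAM J. Discrete Math.* 29 (2015).
6. G. Elekes, Cs. D. Tóth, Incidences of not-too-degenerate hyperplanes, *Proc. 21st Symposium on Computational Geometry* (2005).
7. P. Erdős, On sets of distances of $n$ points, *Amer. Math. Monthly* 53 (1946).
8. P. Erdős, R. K. Guy, Distinct distances between lattice points, *Elem. Math.* 25 (1970).
9. J. Fox, J. Pach, A. Sheffer, A. Suk, J. Zahl, A semi-algebraic version of Zarankiewicz's problem, *J. Eur. Math. Soc.* 19 (2017).
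10. L. Guth, N. H. Katz, On the Erdős distinct distances problem in the plane, *Ann. of Math.* 181 (2015).
11. B. Hanson, B. Lund, O. Roche-Newton, On distinct perpendicular bisectors and pinned distances in finite fields, *Finite Fields Appl.* 37 (2016).
12. Y. Jing, S. Wu, Near diagonal additive energy bound for points on algebraic surfaces, arXiv:2608.14467.
13. S. Lee, C. Pohoata, D. G. Zhu, The Minkowski grid has robustly many repeated distances, arXiv:2607.05374.
14. H. Lefmann, T. Thiele, Point sets with distinct distances, *Combinatorica* 15 (1995).
15. B. Lund, A refined energy bound for perpendicular bisectors, arXiv:1604.02059.
16. B. Lund, A. Sheffer, F. de Zeeuw, Bisector energy and few distinct distances, arXiv:1411.6868.
17. J. Matoušek, Efficient partition trees, *Discrete Comput. Geom.* 8 (1992).
18. OpenAI, The higher-dimensional Erdős distinct-distances conjecture, preprint, September 2026.
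19. OpenAI, preprint on the weak pinned planar distance theorem, 2026; as quoted in arXiv:2611.32669.
20. J. Pach, M. Sharir, On the number of incidences between points and curves, *Combin. Probab. Comput.* 7 (1998).
21. J. Solymosi, V. H. Vu, Near optimal bounds for the Erdős distinct distances problem in high dimensions, *Combinatorica* 28 (2008).
22. J. Tidor, H.-H. H. Yu, D. Zakharov, The Erdős distinct distances problem in $\mathbb R^3$, arXiv:2608.14454.
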